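\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\br}{\underline{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{Regression Is as Hard as Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Row sampling solves an $n\times d$ least squares problem to constant relative error with $O(\nnz(A)+d^{\omega+\theta})$ operations, for any $\theta>0$. The second term is usually treated as unavoidable. Yet it is an old open problem whether even solving a linear system exactly is as hard as matrix multiplication. We prove that it is. An algebraic computation tree over the reals, even a randomized one, needs $\Omega(d^\omega)$ operations to solve a $d\times d$ linear system, to approximate $\ell_p$ regression within any factor, or to find a row sample of any finite distortion. For tall matrices, exact least squares and deterministic row sampling both require the larger cost of the rectangular product $A^TA$.

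The proofs turn a solver into a barrier function for a convex set. Minimizing linear functions against this barrier recovers the support function of the set, whose third derivative contains a matrix product.
\end{abstract}

\section{Introduction}

Given $A\in\R^{n\times d}$ and $b\in\R^n$, the $\ell_p$ regression problem is
\[
\min_x\ \|Ax-b\|_p .
\]
When $n\gg d$, the fastest algorithms first replace $A$ by a much shorter matrix \cite{CW13,NN13}. Li, Miller and Peng \cite{LMP13} showed that for $p=2$ and constant accuracy, $O(d\log d)$ rescaled rows of $A$ that serve this purpose can be found in $O(\nnz(A)+d^{\omega+\theta})$ time. Here $\omega$ is the exponent of matrix multiplication. Later work simplified the sampling \cite{CLM15}, reduced the number of rows for other norms \cite{CP15,RR26}, and removed lower order factors from the running time \cite{CSWZ23}. The term $d^\omega$ has stayed.

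Li, Miller and Peng justify this term on the grounds that a $d\times d$ regression problem costs $d^\omega$ in any case. That statement has been a working assumption. Inversion, determinants and linear systems all reduce to matrix multiplication \cite{Str69,BH74}. The converse is known for inversion, and for the determinant by the theorem of Baur and Strassen \cite{BS83}. For linear systems it is a classical open problem of algebraic complexity; see \cite[Chapter 16]{BCS97}. The obstacle is that a solver returns only $d$ numbers. Differentiating them does not help, since the gradient of $c^TA^{-1}b$ with respect to $A$ has rank one.

The existing evidence of hardness consists of reductions among linear system problems \cite{KZ17,BV21}, bounds on the number of matrix--vector products \cite{BHSW20}, and reductions from triangle detection to highly accurate spectral estimates \cite{MNS18}.

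We prove the converse for linear systems, and extend it to the randomized and approximate algorithms used for regression. Table~\ref{tab} lists the results. None of them relies on a conjecture, and they hold whatever the value of $\omega$ is. For tall matrices we write $n=d^k$, and $\omega(1,k,1)$ denotes the exponent of a $d\times n$ by $n\times d$ product.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|l|}
\hline
Problem & \textbf{Lower bound} & Upper bound\\
\hline
Linear system, exact & $d^\omega$ & $d^{\omega+\theta}$ \cite{Str69,BH74}\\
Dense Laplacian system, exact & $d^\omega$ & $d^{\omega+\theta}$\\
Planar positive definite system of size $N$, exact & $N^{\omega/2}$ & $N^{\omega/2+\theta}$ \cite{LRT79}\\
\hline
Least squares, constant factor & $d^\omega$ & $\nnz(A)+d^{\omega+\theta}$ \cite{LMP13}\\
Row sampling & $d^\omega$ & $\nnz(A)+d^{\omega+\theta}$ \cite{LMP13}\\
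\hline
Least squares, exact & $d^{\omega(1,k,1)}$ & $d^{\omega(1,k,1)+\theta}$ (normal equations)\\
Row sampling, deterministic & $d^{\omega(1,k,1)}$ & \\
\hline
\end{tabular}
\caption{Operation counts, with constants omitted. The lower bounds are proved here, and all but the last allow randomization.}
\label{tab}
\end{table}

The closest earlier work is by Andrews \cite{And22}, building on Andrews and Forbes \cite{AF22}. He proved that every nonzero polynomial in the ideal of $r\times r$ minors is as hard as multiplying matrices of size $\Omega(r)$, in the sense of border complexity, and applied this to identity testing. Our Lemma~\ref{lem:cone} is a version of his theorem for symmetric matrices, with a different proof. For unstructured matrices and rational operations, his theorem can replace that lemma. In that setting our contribution is the reduction from solvers and samplers to such polynomials, a consequence we have not seen drawn. His bound depends only on the size of the minors, so it stops at $d^\omega$. Our method also gives the rectangular bounds and handles square roots. The bound for deterministic sampling is in the spirit of the work of Lickteig and of B\"urgisser and Lickteig \cite{Lic90,BL92}, which relates testing an identity to computing it. Passing to a limit of nearby smooth solutions also appears in B\"urgisser's work on factors \cite{Bur04}.

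\section{Overview}

Our algorithms are algebraic computation trees, defined in Section~\ref{sec:prelim}. They may use $+,-,\times,\div$, comparisons and arbitrary real constants. A randomized algorithm must succeed with probability at least $2/3$ on each valid input. All constants hidden in $\Omega(\cdot)$ are absolute. We begin with exact solvers.

\begin{theorem}\label{thm:exact}
Each of the following needs $\Omega(d^\omega)$ operations.
\begin{enumerate}
\item A randomized algorithm that solves $Ax=b$ on some nonempty open set of inputs $(A,b)$. Here $A$ ranges over all $d\times d$ matrices, or over the symmetric ones.
\item A deterministic algorithm that solves all $d\times d$ positive definite systems, even if it may also take square roots.
\item An algorithm as in (a), where $A$ ranges over the symmetric matrices supported on the diagonal and the edges of a certain planar graph with $N=6d^2+4d$ vertices and maximum degree three.
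\end{enumerate}
\end{theorem}

The open set is arbitrary. It can consist of matrices close to the identity, or of strictly diagonally dominant matrices with negative entries on the edges. The latter are grounded graph Laplacians, for which approximate solves take nearly linear time \cite{ST14}. Part (c) shows that nested dissection has the optimal exponent.

Approximation does not remove the $d^\omega$ term for general matrices.

\begin{theorem}\label{thm:approx}
Let $n\ge d$, $p\in[1,\infty]$, $\delta\in(0,1)$ and $\gamma\ge1$. A randomized algorithm needs $\Omega(d^\omega)$ operations for each of the following tasks.
\begin{enumerate}
\item Given a nonsingular $A\in\R^{d\times d}$ and $b$, find $x$ with $\|Ax-b\|_p\le(1-\delta)\|b\|_p$.
\item Given $A\in\R^{n\times d}$ and $b$, find $x$ with $\|Ax-b\|_p\le\gamma\min_y\|Ay-b\|_p$.
\item Given $A\in\R^{n\times d}$, list at most $n/2$ rows that span its row space.
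\item Given $A\in\R^{n\times d}$, find upper bounds on its leverage scores with sum at most $n/2$.
\item Decide whether a $d\times d$ matrix is singular.
\end{enumerate}
\end{theorem}

A row sample with finite distortion in any norm spans the row space, so (c) covers all forms of row sampling. Hence the exponent in the running time of \cite{LMP13} is optimal. The next theorem shows what that running time owes to approximation and to randomness.

\begin{theorem}\label{thm:tall}
Let $n=d^k\ge3d$. Each of the following needs $\Omega(d^{\omega(1,k,1)})$ operations.
\begin{enumerate}
\item A randomized algorithm that solves $n\times d$ least squares exactly on some nonempty open set of inputs.
\item A deterministic algorithm that lists, for every $A\in\R^{n\times d}$, at most $n/2$ rows that span its row space.
\end{enumerate}
\end{theorem}

Suppose that $\omega>2$, and take $n\approx d^{\omega-1}$. Randomized row sampling then costs $O(d^{\omega+\theta})$, while both tasks above cost $\Omega(d^{\omega(\omega+1)/3})$. This is a polynomial gap.

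The argument for linear systems has three steps. First, the denominators of a solver vanish on singular matrices. They therefore give a cheap barrier for the cone of symmetric matrices $S$ with
\[
\begin{bmatrix}I&Y\\Y^T&S\end{bmatrix}\succ0,\qquad\text{that is,}\qquad S\succ Y^TY .
\]
Second, for $W\succ0$ the minimum of $\ip WS$ plus a small multiple of the barrier approaches the value at the vertex of the cone. That value is $\ip W{Y^TY}$, a cubic form that contains matrix multiplication. Third, minimizing over some of the variables does not increase the rank bound that a program gives for a third derivative. We never have to find the minimizer, so it does not matter that the barrier is nonconvex or has unwanted poles.

The results have limitations. They count arithmetic operations, and say nothing about bit complexity. Only Theorem~\ref{thm:exact}(b) allows square roots. The hard inputs for Theorem~\ref{thm:approx} are nearly singular, which is unavoidable in this model: a tree can read $L$ bits of every entry with $O(d^2L)$ comparisons and return a stored answer. Finally, we do not know whether the rectangular bound holds for deterministic approximate regression by methods other than row sampling.

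\section{Preliminaries}\label{sec:prelim}

We write $\ip WS=\tr(W^TS)$. A \emph{box} is a nonempty product of bounded open intervals.

A \emph{computation tree} is a finite rooted tree. An arithmetic node applies one of $+,-,\times,\div$ to two inputs, real constants or earlier values. Division by zero aborts the run. A comparison node branches on the sign of a value. A leaf names the real outputs and carries any discrete output, such as a list of rows. The number of operations is the depth. A randomized algorithm with $T$ operations is a random tree of depth at most $T$, whose shape and constants depend measurably on a seed. This covers the row selection of \cite{LMP13}, whose authors note that their matrix square root can be avoided.

A \emph{program} is a sequence of steps $t_j=\ell_j\ell_j'$, $t_j=\ell_j/\ell_j'$ or $t_j=\sqrt{\ell_j}$. Here $\ell_j,\ell_j'$ are affine functions of the inputs and of $t_1,\dots,t_{j-1}$. The outputs are affine functions of the inputs and the $t_j$. The \emph{cost} is the number of steps. A program is \emph{regular} at a point if all divisors are nonzero and all radicands are positive there. The regular points form an open set, on which the outputs are analytic.

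A polynomial $F_0$ has \emph{border cost} at most $T$ if it is the value at $\epsilon=0$ of a real polynomial $F_\epsilon$, in $\epsilon$ and the same variables, that is computed for each $\epsilon\ne0$ by a program consisting of at most $T$ multiplications.

Storing values as unreduced fractions takes at most three multiplications per operation. This gives the following.

\begin{fact}\label{fact:frac}
Along a path in a tree of depth $T$, each value is a quotient $P/Q$ of polynomials, with $Q\neq0$ at every input for which that value is computed. All these polynomials are computed together by at most $3T$ multiplications.
\end{fact}

Let $\br(a,b,c)$ be the real border rank of the trilinear form $\tr(XYZ)$, where the matrices have sizes $a\times b$, $b\times c$ and $c\times a$. It is symmetric and monotone, and multiplying one argument by an integer $j$ increases it by a factor of at most $j$. It is at least the complex border rank. Bini's theorem and its rectangular form (see \cite[Chapters 15 and 20]{BCS97} and \cite{LR83}) therefore give the next fact.

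\begin{fact}\label{fact:bini}
$\br(m,m,m)\ge m^\omega$, and for $n=d^k$ we have $\br(d,n,d)\ge d^{\omega(1,k,1)}\ge(nd^2)^{\omega/3}$.
\end{fact}

A cubic form has \emph{border product rank} at most $T$ if it is a limit of sums of $T$ products of three linear forms. The set of such forms is closed.

\begin{fact}\label{fact:six}
Suppose a cubic form has border product rank at most $T$, and becomes a nonzero multiple of $\tr(XYZ)$ when some variables are set to zero. Then $\br(a,b,c)\le6T$.
\end{fact}

Indeed, the part of a product of three linear forms that is trilinear in $X,Y,Z$ is a sum of six rank one tensors, and taking this part is continuous.

We use standard properties of semialgebraic sets and functions \cite{BCR98,vdD98}. They are closed under first order definitions, which include infima, limits and derivatives. A semialgebraic set has finitely many components, all semialgebraic. It contains a box if it has positive measure.

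\begin{fact}\label{fact:sa}
\leavevmode
\begin{enumerate}
\item A semialgebraic family of nonempty sets has a semialgebraic choice function. A semialgebraic function on an open set is $C^4$ on a dense open subset.
\item Let $g(z,s)$ be semialgebraic, and defined for each $z$ in a box and all sufficiently small $s>0$, depending on $z$. Then $g$ is defined and $C^4$ on $B\times(0,s_1)$, for some smaller box $B$ and some $s_1>0$.
\item A bounded semialgebraic function $g(s)$ has a limit $g_0$ as $s\downarrow0$. For some integer $j$, we have $|g(s)-g_0|\le s^{1/j}$ whenever $0<s<1/j$.
\end{enumerate}
\end{fact}

Parts (a) and (b) follow from definable choice and $C^4$ cell decomposition, and (c) from Puiseux expansion.

\section{Barriers and Support Functions}\label{sec:barrier}

The quantity that we carry from an algorithm to a matrix product is the rank of a third derivative.

\begin{definition}
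A semialgebraic function $h$ is \emph{$T$-simple} if, for a dense set of points in the interior of its domain, $h$ is $C^3$ near the point and its cubic Taylor term there has border product rank at most $T$.
\end{definition}

By continuity, the same bound then holds at every interior point near which $h$ is $C^3$.

\subsection{Critical Values and Limits}

The first lemma combines two familiar ideas. One is the Lagrangian form of reverse mode differentiation. The other is Wigner's rule that a stationary point known to first order determines the stationary value to third order.

\begin{lemma}\label{lem:crit}
Let $\Psi(z,y)$ be a polynomial of degree at most two plus the output of a program of cost $T$. Let $h$ be semialgebraic. Suppose that for each $z$ in its domain there is a regular point $(z,y)$ with
\[
\partial_y\Psi(z,y)=0\qquad\text{and}\qquad\Psi(z,y)=h(z).
\]
Then $h$ is $T$-simple.
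\end{lemma}

\begin{proof}
By Fact~\ref{fact:sa}(a) we can choose $y=y(z)$ semialgebraically, and it suffices to consider a point $z_0$ near which $y(z)$ is $C^4$.

Regard the $t_j$ as new variables. According to its type, step $j$ is the equation $g_j=0$, where $g_j$ is
\[
\ell_j\ell_j'-t_j,\qquad t_j\ell_j'-\ell_j,\qquad\text{or}\qquad t_j^2-\ell_j .
\]
Let $t(z,y)$ be the computed values, and write $\Psi(z,y)=Q(z,y,t(z,y))$ with $\deg Q\le2$. Define
\[
\Lambda(z,y,t,\mu)=Q(z,y,t)+\sum_{j=1}^T\mu_jg_j(z,y,t).
\]
This polynomial has degree at most three, and its cubic part is a sum of $T$ products of three linear forms.

At a regular point the matrix $\partial_tg$ is triangular with nonzero diagonal. So there is a unique $\mu(z)$ that makes $\partial_t\Lambda=0$ at $y=y(z)$, $t=t(z,y(z))$, and it is $C^4$ in $z$. At this point $\partial_\mu\Lambda=g=0$. Differentiating the identity $\Psi(z,y)=\Lambda(z,y,t(z,y),\mu)$ in $y$ also gives $\partial_y\Lambda=\partial_y\Psi=0$. Thus $\xi(z)=(y(z),t(z,y(z)),\mu(z))$ is a critical point of $\Lambda(z,\cdot)$, with value $h(z)$.

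Let $\hat\xi(z)$ be the affine Taylor approximation of $\xi$ at $z_0$. Since $\xi(z)$ is critical,
\[
\Lambda(z,\hat\xi(z))-h(z)=O\big(\|\hat\xi(z)-\xi(z)\|^2\big)=O\big(\|z-z_0\|^4\big).
\]
The cubic Taylor term of $h$ at $z_0$ is therefore the cubic part of $\Lambda$ composed with a linear map. It is a sum of $T$ products of three linear forms.
\end{proof}

Pointwise limits do not normally preserve derivatives, but semialgebraic limits do so at most points.

\begin{lemma}\label{lem:limit}
Let $h_s(z)$ be semialgebraic in $(z,s)$. Suppose that for each $z$ in an open semialgebraic set, it is defined for all sufficiently small $s>0$ and has a finite limit $h(z)$ as $s\downarrow0$. If every $h_s$ is $T$-simple, then so is $h$.
\end{lemma}

The proof is in Appendix~\ref{app}.

\subsection{Minimizing Against a Barrier}

Let $\Omega$ be an open semialgebraic set of pairs $(u,y)$, with fibers $\Omega_u=\{y:(u,y)\in\Omega\}$. Let $Z$ be an open semialgebraic set of pairs $(u,w)$ for which $\Omega_u$ is nonempty and every set $\{y\in\Omega_u:\ip wy\le c\}$ is bounded. The \emph{support function} of $\Omega$ is
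\[
h(u,w)=\inf_{y\in\Omega_u}\ip wy,\qquad(u,w)\in Z.
\]
A \emph{barrier} is a continuous function $\Phi:\Omega\to[0,\infty)$ such that $\Phi(u,y)\to\infty$ whenever $y$ tends to a boundary point of $\Omega_u$.

\begin{lemma}\label{lem:support}
\leavevmode
\begin{enumerate}
\item If a program of cost $T$ is regular on $\Omega$ and computes a barrier, then $h$ is $T$-simple.
\item If a nonzero polynomial $F_0(u,y)$ of border cost at most $T$ vanishes on the boundary of every fiber, then $h$ is $(T+2)$-simple.
\end{enumerate}
\end{lemma}

\begin{proof}
For a semialgebraic barrier $\Phi$ and $s>0$, put
\[
\Psi_s(u,w,y)=\ip wy+s\Phi(u,y),\qquad h_s(u,w)=\inf_{y\in\Omega_u}\Psi_s(u,w,y).
\]
The set $K=\{y\in\Omega_u:\Psi_s\le h_s+1\}$ is bounded, and it is closed because $\Phi$ is a barrier. So the infimum is attained in the open set $\Omega_u$. Moreover, $h\le h_s\le\ip wy+s\Phi(u,y)$ for every $y\in\Omega_u$, so $h_s\to h$ as $s\downarrow0$.

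For (a), each $h_s$ is $T$-simple by Lemma~\ref{lem:crit}, applied with $z=(u,w)$. Lemma~\ref{lem:limit} finishes the proof.

For (b), discard those $u$ for which $F_0(u,\cdot)$ is the zero polynomial. They form a proper algebraic set, so this leaves a dense open subset of $Z$. Next remove the zeros of $F_0$ from $\Omega$. Each remaining fiber is dense in the old one, so $h$ is unchanged, and $\Phi=1/F_0^2$ is now a barrier.

Fix $s$, and let $F_\epsilon$ be as in the definition of border cost. For each $(u,w)$, the functions $\ip wy+s/F_\epsilon(u,y)^2$ converge to $\Psi_s$ uniformly on the compact set $K$. Their minimum values $h_{s,\epsilon}(u,w)$ over $K$ thus converge to $h_s(u,w)$. For small $\epsilon$ their minimizers satisfy $\Psi_s<h_s+1$, so they are interior to $K$ and are critical points. Since $1/F_\epsilon^2$ has cost at most $T+2$, Lemma~\ref{lem:crit} shows that $h_{s,\epsilon}$ is $(T+2)$-simple on the set where this holds. Apply Lemma~\ref{lem:limit} as $\epsilon\downarrow0$, and again as $s\downarrow0$.
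\end{proof}

\section{Lower Bounds for Linear Systems and Regression}

Let $m=\lfloor d/3\rfloor$. For $Y\in\R^{m\times2m}$ and symmetric $S\in\R^{2m\times2m}$, define the $d\times d$ matrix
\[
H(Y,S)=\begin{bmatrix}I_m&Y&0\\Y^T&S&0\\0&0&I_{d-3m}\end{bmatrix}.
\]
It is affine in $(Y,S)$, and $H(0,I)=I$. By Schur complements, it is singular exactly when $S-Y^TY$ is singular, and positive definite exactly when $S\succ Y^TY$.

For $W\succ0$, the function $\ip WS$ has bounded sublevel sets on the cone $\{S:S\succ Y^TY\}$, and
\begin{equation}\label{eq:cone}
\inf_{S\succ Y^TY}\ip WS=\ip W{Y^TY}.
\end{equation}
The right side is a cubic form in $(Y,W)$, so it is its own cubic Taylor term at every point. Split $Y=[Y_1,Y_2]$ into halves and set the two diagonal blocks of $W$ to zero. The form becomes
\begin{equation}\label{eq:mm}
2\,\tr(W_{12}^TY_1^TY_2),
\end{equation}
which is matrix multiplication. By Facts~\ref{fact:bini} and~\ref{fact:six},
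\begin{equation}\label{eq:key}
\text{if $\ip W{Y^TY}$ is $T$-simple on some box, then } m^\omega\le6T .
\end{equation}

\begin{lemma}\label{lem:cone}
If a nonzero polynomial $F(Y,S)$ of border cost at most $T$ vanishes whenever $H(Y,S)$ is singular, then $m^\omega\le6(T+2)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:support}(b) to $\Omega=\{(Y,S):S\succ Y^TY\}$, with $u=Y$ and $y=S$. Then use \eqref{eq:cone} and \eqref{eq:key}.
\end{proof}

\subsection{Exact Solvers}

A solver may be correct only on inputs far from the matrices $H(Y,S)$. Its correctness is a polynomial identity, however, and that identity can be moved to any affine family of inputs. We allow complex families for use in Section~\ref{sec:tall}.

\begin{lemma}\label{lem:denom}
Let $M(a)$ be a square matrix and $v(a)$ a vector, both polynomial in the input $a$. Suppose a randomized algorithm with $T$ operations solves $M(a)x=v(a)$ on a nonempty open set of real inputs. Let $\sigma$ be an affine map from a real vector space to the complex inputs, with $\det M(\sigma(z))$ not identically zero. Then some nonzero real polynomial of border cost at most $12T+2$ vanishes at every $z$ for which $M(\sigma(z))x=v(\sigma(z))$ has no complex solution.
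\end{lemma}

\begin{proof}
By Fubini's theorem, some tree is correct on a set of positive measure, and hence so is one of its paths. Write the outputs of this path as in Fact~\ref{fact:frac}, and let $F\ne0$ be the product of their distinct denominators. It takes at most $4T$ multiplications. The output is $P/F$ for a vector $P$ of polynomials, and
\begin{equation}\label{eq:identity}
MP=Fv
\end{equation}
holds on a set of positive measure. So it holds identically, also for complex inputs.

Choose $\eta$ with $F(\sigma(0)+\eta)\ne0$, and substitute $a=\sigma(z)+\epsilon\eta$. Then $F=\epsilon^eG_\epsilon(z)$ for some $e\ge0$ and some complex polynomial $G_\epsilon$ with $G_0\ne0$. Multiplying \eqref{eq:identity} by the adjugate of $M$ shows that $\epsilon^e$ divides $(\det M)P$. Since $\epsilon$ does not divide $\det M$, the power $\epsilon^e$ divides $P$. Cancel it and set $\epsilon=0$. For some polynomial vector $P_0$ we get
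\[
M(\sigma(z))\,P_0(z)=G_0(z)\,v(\sigma(z)).
\]
Thus $G_0(z)=0$ whenever the system has no solution.

The required polynomial is $|G_0|^2$. A complex multiplication takes three real ones, so $|G_\epsilon|^2$ takes at most $12T+2$ multiplications for each real $\epsilon\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}(a)]
Apply Lemma~\ref{lem:denom} with $\sigma(Y,S,\beta)=(H(Y,S),\beta)$. If $H(Y,S)$ is singular, then the system has no solution for almost every $\beta$, so the resulting polynomial vanishes for all $\beta$. Fix a $\beta$ for which it is nonzero as a polynomial in $(Y,S)$. Lemma~\ref{lem:cone} gives $m^\omega\le6(12T+4)$.
\end{proof}

This bound does not depend on inputs of infinite precision. A tree has at most $3^T$ paths, and the two sides of \eqref{eq:identity} have degree $2^{O(T)}$. Suppose the tree is correct on two thirds of a grid with $2^{CT}$ values per coordinate, for a large constant $C$. By the Schwartz--Zippel lemma, one of its paths satisfies \eqref{eq:identity} identically. So integer inputs with $O(d^3)$ bits are already hard.

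\begin{proof}[Proof of Theorem~\ref{thm:exact}(b)]
Run the tree on the systems $H(Y,S)x=\beta$ for $(Y,\beta,S)$ in $D=\{S\succ Y^TY\}$. Partition $D$ according to the path taken and the set of radicands that equal zero. The components of the interiors of the parts are finitely many, and they cover $D$ up to a null set.

Fix one such component $V$. Drop the comparisons from its path, and replace each square root of zero by the constant $0$. This gives a program of cost at most $T$ that is regular on $V$. Among all $(Y,\beta,S)$, let $\Omega$ be the component of its regular set that contains $V$.

The equation $Hx=\beta$ holds on $V$, so it holds on $\Omega$ by analyticity. If $H$ were singular at a point of $\Omega$, a small change in $\beta$ would give an unsolvable system inside $\Omega$. Hence $H$ is nonsingular on the connected set $\Omega$, and so $\Omega\subseteq D$.

Let $\Phi=\sum g^{-2}$, summed over all divisors and radicands $g$ of the program. It has cost at most $3T$. At a boundary point of $\Omega$ the program is not regular. The first divisor or radicand that fails there is continuous near that point, and must be zero at it. So $\Phi$ is a barrier. By Lemma~\ref{lem:support}(a), with $u=(Y,\beta)$ and $y=S$, the support function of $\Omega$ is $3T$-simple.

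For almost every $u$, the fibers of these finitely many sets $\Omega$ have a union that is dense in the cone $\{S\succ Y^TY\}$. For such $u$, the least of their support functions equals \eqref{eq:cone}. One of them therefore agrees with $\ip W{Y^TY}$ on a set of positive measure, and hence on a box. By \eqref{eq:key}, $m^\omega\le18T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}(c)]
We encode a $d\times d$ matrix $X$ using the standard crossover for planar linear circuits. Take a $d\times d$ array of square cells. Cell $(i,j)$ receives a value $x$ on its top side and a value $s$ on its left side. It computes
\[
c=s+x,\qquad x'=c-s,\qquad s'=c+(X_{ij}-1)x
\]
at its center, bottom side and right side, respectively. Its six wires do not cross, and $x'=x$, $s'=s+X_{ij}x$.

Introduce an unknown for every value and an equation for every gate. Add the equation $s=0$ at both ends of each row. This is a square system $B(X)$ with $3d^2+2d$ unknowns. Its solutions correspond to the vectors $x$ on the top boundary with $Xx=0$. So $B(X)$ is affine in $X$ and is singular exactly when $X$ is.

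The graph joining equations to their unknowns has maximum degree three. It is planar, because the incoming wires of each gate are consecutive around it, so the gate can be split into an equation and an unknown. The symmetric matrix
\[
\begin{bmatrix}0&B(X)\\B(X)^T&0\end{bmatrix}
\]
is supported on this graph. Take $X=H(Y,S)$ and repeat the proof of (a) with this matrix in place of $H(Y,S)$.
\end{proof}

\subsection{Approximate Solvers and Row Sampling}

An approximate algorithm satisfies no identity like \eqref{eq:identity}. We show instead that a fast algorithm cannot distinguish a typical rank deficient matrix from its neighbors. Write the $n\times d$ matrices of rank less than $d$ as $UV$, where $U\in\R^{n\times(d-1)}$ and $V\in\R^{(d-1)\times d}$.

\begin{lemma}\label{lem:blind}
Consider a randomized algorithm with $T$ operations on inputs $(A,b)$, where $6(3T+2)<m^\omega$. For almost every $(U,V,b)$, the following holds with probability one. All inputs in some neighborhood of $(UV,b)$ follow the same path, and unless that path aborts, the real outputs are continuous on this neighborhood.
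\end{lemma}

\begin{proof}
Fix a tree, and let $P$ be one of its finitely many nonzero numerators from Fact~\ref{fact:frac}. Choose $(G,\beta)$ with $P(G,\beta)\ne0$, and put
\[
F(Y,S)=P\big(G\,H(Y,S),\ \beta\big).
\]
Then $F(0,I)\ne0$. The substitution is affine, so $F$ takes at most $3T$ multiplications. By Lemma~\ref{lem:cone}, $F$ is nonzero at some point where $H(Y,S)$ is singular. Hence $P(UV,b)$ is a nonzero polynomial in $(U,V,b)$.

So for almost every $(U,V,b)$, each numerator in the tree is either the zero polynomial or nonzero at $(UV,b)$. By induction along the path of such an input, every value is continuous and has constant sign near it. Thus every comparison and every check for division by zero has the same outcome nearby. Fubini's theorem exchanges the random tree and the choice of $(U,V,b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Suppose $6(3T+2)<m^\omega$. In each part we take a point $(U,V,b)$ as in Lemma~\ref{lem:blind} and put $A_0=UV$.

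(a) Consider the conditions that $U$ has full column rank and that the $\ell_p$ distance from $b$ to its range exceeds $(1-\delta)\|b\|_p$. They are open. They can be met by taking any vector outside the range and subtracting its nearest point in the range. So we may choose our point to satisfy them.

Let $A_j\to A_0$ be nonsingular. With probability one, either the algorithm aborts on $(A_j,b)$ for all large $j$, or its outputs $x_j$ converge to some $x_0$. In the second case
\[
\|A_jx_j-b\|_p\to\|A_0x_0-b\|_p>(1-\delta)\|b\|_p .
\]
So the success probability on $(A_j,b)$ tends to zero, a contradiction.

(b) Pad a nonsingular system with zero rows. The optimum is zero, so an algorithm for (b) solves (a). When $n>d$ the optimum need not be small: give one zero row the right hand side $(1-\delta)\|b\|_p/\gamma$, for the fixed vector $b$ used in (a).

(c) Let $J$ be the random set of rows listed on input $A_0$. Take $J$ empty if the run aborts or lists more than $n/2$ rows. Fix a vector $\nu$ outside the row space of $V$, and add $\epsilon\nu$ to row $i$ of $A_0$. For $\epsilon\ne0$ that row lies outside the span of the others, so every correct answer contains it. Letting $\epsilon\to0$, Lemma~\ref{lem:blind} gives $\Pr[i\in J]\ge2/3$. Summing over $i$ gives $2n/3\le\mathbb E|J|\le n/2$, a contradiction.

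(d) The modified row in (c) has leverage score one. With probability at least $2/3$, the algorithm is correct for infinitely many of the values $\epsilon=1/j$. By continuity, its outputs on $A_0$ are then nonnegative, have sum at most $n/2$, and are at least one in coordinate $i$. A single run can have this property for at most $n/2$ indices $i$, which gives the same contradiction.

(e) The probability of answering ``singular'' on nonsingular $A_j\to A_0$ converges to that probability on $A_0$. The former is at most $1/3$, and the latter is at least $2/3$.
\end{proof}

\section{Lower Bounds for Tall Matrices}\label{sec:tall}

We now prove Theorem~\ref{thm:tall}. Let $r=\lfloor d/2\rfloor$. Any $n'\ge n/3$ satisfies $\br(r,n',r)\ge\br(d,n,d)/27$. By Fact~\ref{fact:bini}, it is enough to show that $\br(r,n',r)=O(T)$ for one such $n'$.

\subsection{Exact Least Squares}

The real matrices with $A^TA$ singular have high codimension, so they do not enclose a region. Making some rows imaginary turns them into a hypersurface.

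\begin{proof}[Proof of Theorem~\ref{thm:tall}(a)]
The algorithm solves $A^TAx=A^Tb$. Let $Y\in\R^{(n-2d)\times d}$, let $S\in\R^{d\times d}$ be symmetric, and let $\beta\in\R^d$. Apply Lemma~\ref{lem:denom} to the family
\[
A=\begin{bmatrix}\mathrm iY\\ \mathrm iI_d\\S\end{bmatrix},\qquad
b=\begin{bmatrix}0\\0\\\beta\end{bmatrix},\qquad \mathrm i=\sqrt{-1}.
\]
The transpose involves no conjugation, so the system becomes
\[
(S^2-I-Y^TY)\,x=S\beta .
\]
If $S$ is invertible and the matrix on the left is singular, this has no solution for almost every $\beta$. After fixing a suitable $\beta$, we get a nonzero polynomial in $(Y,S)$ that vanishes at all such points and has border cost at most $12T+2$.

Let $\Omega=\{(Y,S):S\succ0,\ S^2\succ I+Y^TY\}$. On the boundary of a fiber, $S\succeq I$ and $S^2-I-Y^TY$ is singular. So the polynomial vanishes there.

Put $S_0=(I+Y^TY)^{1/2}$. The square root is operator monotone, so every $S$ in the fiber satisfies $S\succeq S_0$. The fiber also contains $(1+\epsilon)S_0$ for all $\epsilon>0$. For $W\succ0$ the support function is therefore
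\[
h(Y,W)=\ip W{(I+Y^TY)^{1/2}}=\tr\,W+\tfrac12\ip W{Y^TY}+O(\|W\|\,\|Y\|^4).
\]
It is $(12T+4)$-simple by Lemma~\ref{lem:support}(b). It is also smooth, so the rank bound applies at $(Y,W)=(0,I)$. The cubic Taylor term there is $\frac12\ip W{Y^TY}$. Splitting off two groups of $r$ columns as in \eqref{eq:mm}, Fact~\ref{fact:six} gives $\br(r,n-2d,r)\le6(12T+4)$.
\end{proof}

The first $n-2d$ rows do not have to be dense. If they are confined to a sparsity pattern, the same proof shows that $\ip W{Y^TY}$ has border product rank $O(T)$ on that pattern.

\subsection{Deterministic Row Sampling}

A deterministic algorithm must verify that each discarded row lies in the span of the rows it keeps. We turn this verification into a penalty function.

\begin{proof}[Proof of Theorem~\ref{thm:tall}(b)]
Consider the inputs $[Y,YX]$, with $Y\in\R^{n\times r}$ and $X\in\R^{r\times(d-r)}$. Choose one of them, $A_0=[Y_0,Y_0X_0]$, such that every numerator in the tree that vanishes at $A_0$ vanishes on all of them. Let $J$ be the set of rows listed on $A_0$.

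Let $f$ be the sum of the squares of the values that comparisons found to be zero along the path of $A_0$. It is computed by a program of cost at most $T$ that is regular near $A_0$. An input near $A_0$ follows the same path exactly when $f=0$. By the choice of $A_0$, all nearby inputs of the form $[Y,YX]$ do so.

Now restrict the input. Each row $i\in J$ is $[y_i,y_iX]$, where $y_i$ is fixed to be row $i$ of $Y_0$. The other $n'=n-|J|$ rows form a free matrix $[Y',C]$. This input is affine in $(X,Y',C)$, so $f$ still has cost at most $T$. Near $A_0$, if $f=0$ then the rows in $J$ span the row space, which forces $C=Y'X$. We saw that the converse also holds.

Choose a small closed ball $K$ around the value of $C$ at $A_0$. Then choose a box around the value of $(X,Y')$ at $A_0$, so small that $Y'X$ stays in the interior of $K$. For $(X,Y')$ in this box and any $W$, put
\[
h_s(X,Y',W)=\min_{C\in K}\ \big\{\ip WC+f(X,Y',C)/s\big\}.
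\]
The function $f$ is continuous and nonnegative, and its only zero in $K$ is $C=Y'X$. So the minimizers $C_s$ tend to $Y'X$ as $s\downarrow0$. In particular, they are critical points for small $s$. Since $\ip W{C_s}\le h_s\le\ip W{Y'X}$, we also have $h_s\to\ip W{Y'X}$.

By Lemmas~\ref{lem:crit} and~\ref{lem:limit}, the form $\ip W{Y'X}$ is $T$-simple. Fact~\ref{fact:six} gives $\br(n',r,d-r)\le6T$, where $n'\ge n/2$.
\end{proof}

\appendix
\section{Deferred Proof from Section~\ref{sec:barrier}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:limit}]
Start with any box in the domain of $h$. We find a smaller box on which $h_s$ converges uniformly, together with its derivatives in $z$ up to order three. By Fact~\ref{fact:sa}(b), we may assume that $h_s(z)$ is defined and $C^4$ on $B\times(0,s_1)$.

Let $g(z,s)$ be $h_s(z)$ or one of these derivatives, and put $\hat g=g/(1+|g|)$. By Fact~\ref{fact:sa}(c), each $z\in B$ has a limit $\hat g_0(z)$ and an integer $j>1/s_1$ such that
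\[
|\hat g(z,s)-\hat g_0(z)|\le s^{1/j}\qquad\text{for }0<s<1/j .
\]
For fixed $j$, the points $z$ with this property form a semialgebraic set. Countably many such sets cover $B$, so one has positive measure and contains a box. On that box $\hat g$ converges uniformly.

The limit $\hat g_0$ is semialgebraic. After shrinking the box again, it is identically $1$, identically $-1$, or bounded away from both. Accordingly, $g$ tends uniformly to $+\infty$, to $-\infty$, or to a bounded function. We shrink the box in this way for each of the finitely many choices of $g$.

For $g=h_s$ the third case holds, because $h$ is finite. If it holds for some $g$ of order at most two, then by the mean value theorem no first derivative of $g$ can tend uniformly to $+\infty$ or to $-\infty$. By induction, all derivatives up to order three converge uniformly.

Hence $h$ is $C^3$ on the final box, and its cubic Taylor term at each point is the limit of those of $h_s$. Each $h_s$ is $T$-simple and $C^3$ there, so these terms have border product rank at most $T$. The same holds for their limit. The starting box was arbitrary, so $h$ is $T$-simple.
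\end{proof}

\end{document}
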